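\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{rectification}{Rectification Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Aut}{\mathcal{A}ut}
\newcommand{\Inn}{\mathcal{I}nn}
\newcommand{\Out}{\mathcal{O}ut}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\wS}{\widetilde{S}}

\begin{document}
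\title[Smooth and analytic equivalence of Poisson structures]{Smooth and analytic equivalence of Poisson structures around Poisson submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an embedded Poisson submanifold of a smooth or real analytic Poisson manifold $(M,\pi)$. With no further hypothesis, we classify the germs along $P$ of Poisson structures which are locally equivalent to $\pi$. The invariants are a holonomy class in degree one and a Casimir-valued class in degree two, and the only constraint on them is an obstruction in degree three. For a symplectic leaf, the coefficients are local systems whose stalks are determined by the transverse Poisson structure. Using Artin approximation, we deduce that formally equivalent analytic structures are analytically equivalent around any leaf with linearizable reductive transverse structure and finite holonomy, in particular around any leaf with semisimple isotropy. This gives an analytic normal form theorem around symplectic leaves and an analytic rigidity theorem around Poisson submanifolds.
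\end{abstract}
\maketitle

\section{Introduction}

An embedded submanifold $P$ of a Poisson manifold $(M,\pi)$ is a \textbf{Poisson submanifold} when the functions vanishing on it form an ideal for the bracket. We study germs of Poisson structures along $P$, in the smooth or in the real analytic category, so we may take $P$ to be closed. Sheaves will be sheaves on $P$. Thus $\cO$ is the sheaf of germs, at points of $P$, of functions on $M$, and $I\subset\cO$ is the ideal of $P$.

An \textbf{equivalence} from $\pi$ to a Poisson structure $\pi'$, over an open set $W\subset P$, is a germ along $W$ of a diffeomorphism $\varphi$ such that
\[\varphi_{|W}=\id,\qquad d\varphi_{|T_WM}=\id,\qquad \varphi_*\pi=\pi'.\]
The structures are \textbf{equivalent} if there is an equivalence over $P$, and \textbf{locally equivalent} if there is one near each point of $P$. They are \textbf{formally equivalent} if some smooth $\varphi$ satisfies the first two conditions over $P$, and the third to infinite order along $P$. In all three cases $\pi$ and $\pi'$ have the same first jet along $P$, and so they induce the same Lie algebroid $A_P=T^*_PM$.

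M\u{a}rcu\c{t} \cite{Ma12} proved that the first jet determines the formal equivalence class when $H^2(A_P;\mathcal{S}^k(TP^{\circ}))=0$ for all $k\geq2$. This raises two questions. What are the invariants of a germ along $P$, when its first jet does not determine it? And are formally equivalent analytic structures analytically equivalent? We reduce the first question, in complete generality, to the local problem. We then use the result to answer the second for the principal examples of \cite{Ma12}.

Two sheaves enter the classification. The first is the sheaf $\cC\subset I^2$ of \textbf{Casimir functions} vanishing to second order along $P$. For the second, let $\Aut$ be the sheaf of equivalences from $\pi$ to itself. Such an automorphism is \textbf{inner} if it is locally the time-one flow of a time-dependent Hamiltonian in $I^2$. The inner automorphisms form a normal subsheaf $\Inn$, and the quotient
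\[\Out:=\Aut/\Inn\]
acts on $\cC$. For $\rho\in H^1(P;\Out)$, we write $\cC^{\rho}$ for the twist of $\cC$ by a cocycle representing $\rho$.

Let $\cM(\pi)$ be the set of germs along $P$ which are locally equivalent to $\pi$, modulo equivalence. For such a germ $\pi'$, the local equivalences from $\pi$ to $\pi'$, taken modulo $\Inn$, form an $\Out$-torsor $\cT(\pi')$. We call its class in $H^1(P;\Out)$ the \textbf{outer holonomy} of $\pi'$ relative to $\pi$.

\begin{theorem}\label{T:class}
Let $P$ be an embedded Poisson submanifold of $(M,\pi)$. The following hold in the smooth and in the analytic category.
\begin{itemize}
\item[(a)] A class $\rho\in H^1(P;\Out)$ is the outer holonomy of an element of $\cM(\pi)$ if and only if an obstruction class $\mathrm{ob}(\rho)\in H^3(P;\cC^{\rho})$ vanishes.
\item[(b)] The elements of $\cM(\pi)$ with trivial outer holonomy are in natural bijection with the orbit space
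\[H^2(P;\cC)\big/H^0(P;\Out)\]
of an affine action of the group $H^0(P;\Out)$.
\end{itemize}
\end{theorem}

Two germs have the same outer holonomy relative to $\pi$ exactly when one has trivial outer holonomy relative to the other. So (b), applied with other base points, describes all of $\cM(\pi)$.

When $P$ is a \textbf{symplectic leaf} $S$, the invariants are topological. Fix $x\in S$ and a transversal $N$ through $x$, with transverse Poisson structure $\pi_N$. Let $\cC(N)$ and $\Out(N)$ be the groups defined above for the Poisson submanifold $\{x\}\subset N$.

\begin{theorem}\label{T:leaf}
Let $S$ be an embedded symplectic leaf. The following hold in the smooth and in the analytic category.
\begin{itemize}
\item[(a)] A Poisson structure $\pi'$ with the same first jet as $\pi$ along $S$ is locally equivalent to $\pi$ if and only if $\pi'_N$ is equivalent to $\pi_N$ at $x$.
\item[(b)] The sheaves $\cC$ and $\Out$ are locally constant, with stalks $\cC(N)$ and $\Out(N)$.
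\end{itemize}
\end{theorem}

Hence the germs along $S$ with given first jet and given transverse structure are classified by a class in $H^1(\pi_1(S,x);\Out(N))$ and an orbit of degree two classes of $S$ with local coefficients. The following special case is immediate.

\begin{corollary}\label{C:sc}
If $S$ is simply connected, then $\cM(\pi)\cong\mathrm{Hom}(\pi_2(S),\cC(N))/\Out(N)$. If moreover $\pi_2(S)$ is torsion, then every germ along $S$ is determined, up to equivalence, by its first jet and the equivalence class of its transverse structure.
\end{corollary}

We turn to the second question. The germs of all Casimir functions form a local system on $S$. We call its monodromy group the \textbf{Casimir holonomy group}, and we denote the corresponding covering by $\wS\to S$. For a regular leaf this is the usual holonomy group.

\begin{theorem}\label{T:conv}
Let $S$ be an embedded symplectic leaf of an analytic Poisson manifold $(M,\pi)$. Assume that the isotropy Lie algebra is reductive, that the transverse structure is analytically linearizable, and that the Casimir holonomy group is finite. Then every analytic Poisson structure which is formally equivalent to $\pi$ along $S$ is analytically equivalent to $\pi$.
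\end{theorem}

Neither the leaf nor the isotropy has to be compact, and no cohomology has to vanish. The finiteness assumption cannot be dropped (Example \ref{Ex}).

Fix an analytic tubular neighborhood of $S$, and let $\pi^1_S$ be the corresponding \textbf{first order approximation} of Vorobjev \cite{Vo01}. We say that $\pi$ is formally, or analytically, \textbf{linearizable} around $S$ if it is formally, or analytically, equivalent to $\pi^1_S$. The next result extends Conn's analytic linearization theorem from points to leaves.

\begin{corollary}\label{C:nf}
Let $S$ be an embedded symplectic leaf of an analytic Poisson manifold $(M,\pi)$, with reductive isotropy Lie algebra.
\begin{itemize}
\item[(a)] Assume that the flat bundle formed by the centers of the isotropy Lie algebras has finite monodromy. If $\pi$ is formally linearizable around $S$, then it is analytically linearizable.
\item[(b)] If $A_S/[TS^{\circ},TS^{\circ}]$ is the Atiyah algebroid of a simply connected principal bundle $Q$ with compact structure group and $H^2(Q;\R)=0$, then $\pi$ is analytically linearizable around $S$.
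\end{itemize}
\end{corollary}

For semisimple isotropy we obtain the whole moduli space.

\begin{corollary}\label{C:ss}
Let $S$ be an embedded symplectic leaf of an analytic Poisson manifold $(M,\pi)$, with nonzero semisimple isotropy Lie algebra. The analytic germs along $S$ with the same first jet as $\pi$ are classified by the vector space $H^2(S;\cC)$. Two of them are analytically equivalent if and only if they are formally equivalent. They are all equivalent if and only if $H^2(\wS;\R)=0$.
\end{corollary}

Our last results concern Poisson submanifolds which need not be leaves. A leaf $S$ has \textbf{compact Poisson homotopy cover} if $A_S$ is the Atiyah algebroid of a principal bundle $Q_S\to S$ whose total space is compact, connected and simply connected.

\begin{theorem}\label{T:sub}
Let $P$ be an embedded Poisson submanifold of an analytic Poisson manifold $(M,\pi)$. Assume that $P$ is a union of leaves with compact Poisson homotopy covers, and that $\pi$ is formally linearizable around each of them. Let $\pi'$ be an analytic Poisson structure with the same first jet along $P$. If $\pi'$ is formally equivalent to $\pi$ along each leaf in $P$, then it is analytically equivalent to $\pi$ along $P$.
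\end{theorem}

\begin{corollary}\label{C:rigid}
Let $P$ be an embedded Poisson submanifold of an analytic Poisson manifold $(M,\pi)$. Assume that $P$ is a union of leaves $S$ with compact Poisson homotopy covers satisfying $H^2(Q_S;\R)=0$. Then every analytic Poisson structure with the same first jet as $\pi$ along $P$ is analytically equivalent to $\pi$. This applies to the unit sphere in the dual of a compact semisimple Lie algebra.
\end{corollary}

\subsection*{Some related results}
At a point with semisimple isotropy, linearization is due to Weinstein \cite{We} in the formal category and to Conn \cite{Co84} in the analytic one; for compact semisimple isotropy, Conn \cite{Co85} also proved it in the smooth one. We do not contribute to the local problem. We use Conn's analytic theorem, and its extension by Zung \cite{Zu}, as input.

The closest predecessor of Theorems \ref{T:class} and \ref{T:leaf} is the work of Vorobjev \cite{Vo05}. He introduced a Casimir-valued class of degree two for leaves whose linear transverse structure has vanishing first Poisson cohomology. For compact semisimple isotropy he showed that it is the obstruction to smooth linearization, which explains the examples of Davis and Wade \cite{DW}; see also Brahic \cite{Bra}. Holonomy modulo inner automorphisms appears in the work of Fernandes \cite{Fe}. Fischer and Laurent-Gengoux \cite{FL} classified the \emph{formal} neighborhoods of a leaf of a singular foliation with arbitrary transverse model, and we borrow the term outer holonomy from them. They leave aside germs and Poisson structures.

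Corollaries \ref{C:nf}(b) and \ref{C:rigid} turn Corollaries 1.2, 1.5, 1.6 and 1.7 of \cite{Ma12} (numbered as in the arXiv version) into analytic statements. The smooth normal form theorem around compact leaves is due to Crainic and M\u{a}rcu\c{t} \cite{CrMa}. Smooth rigidity around compact Poisson submanifolds was proved in \cite{Ma14,FM} by the Nash--Moser method; unlike Corollary \ref{C:rigid}, those results allow integrations which are not simply connected.

Lagrangian bisections are treated as inner automorphisms by Bursztyn and Weinstein \cite{BW}. The cohomological formalism we use is that of crossed modules \cite{Bre}, which Yekutieli \cite{Ye} applied to formal Poisson deformations. The geometric ingredient that makes it work for germs is Proposition \ref{P:van}, a nonlinear version of Cartan's Theorem B for Lagrangian bisections.

\section{Bisections along a Poisson submanifold}

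Sections 2 and 3 and the Appendix apply to both categories. Time-dependent objects are smooth, or analytic, jointly in $t\in[0,1]$. Cohomology classes are represented by \v{C}ech cocycles, and covers are refined without mention. We write $X_f=\{f,\cdot\}$. Since $I^2$ is a Poisson ideal, $X_f\in I^2\X$ for $f\in I^2$, where $\X$ is the sheaf of vector fields.

\subsection*{Gluing germs}
By Grauert's embedding theorem \cite{Gr}, analytic manifolds carry analytic Riemannian metrics. So tubular neighborhoods, the relative Poincar\'e lemma and Moser's method are available in both categories.

Germs of manifolds along the members of an open cover of $W\subset P$ can be glued along a cocycle of germs of diffeomorphisms. The result is Hausdorff after shrinking, by the argument used to construct complexifications \cite{WB}. Suppose that the cocycle consists of equivalences $a_{ij}$ from $\pi_j$ to $\pi_i$, where the $\pi_i$ are germs of Poisson structures on $M$. Then the glued manifold $M'$ satisfies $T_WM'=T_WM$, and comparing tubular neighborhoods gives a germ of a diffeomorphism $M'\to M$ inducing this identification. Therefore
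\begin{equation}\label{E:glue}
a_{ij}=\varphi_i^{-1}\varphi_j,
\end{equation}
where the $\varphi_i$ are equivalences from $\pi_i$ to a single germ $\pi'$ along $W$. In particular,
\[\cM(\pi)=H^1(P;\Aut).\]

\subsection*{The local symplectic groupoid}
We recall some facts from \cite{CDW}. The Poisson manifold $M$ is the Lagrangian unit section of a local symplectic groupoid $(\Sigma,\Omega)$. The target $\bt$ is Poisson, the source $\bs$ is anti-Poisson, and $\{f\circ\bt,g\circ\bs\}=0$. Poisson diffeomorphisms lift uniquely to the germs of these groupoids. Everything is obtained by solving ordinary differential equations \cite{CMS}, so it is analytic when $\pi$ is.

Our sign convention is $i_{X_H}\Omega=-dH$. Choose coordinates on $M$. For a linear function $\xi$, let $\exp(x,\xi)$ be the image of the unit $1_x$ under the time-one flow of $X_{\xi\circ\bt}$. This is a chart on $\Sigma$, in which $\bs(x,\xi)=x$ and $\bt(x,\xi)$ is the image of $x$ under the time-one flow of $X_\xi$. At a unit,
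\[\Omega\big((v,\xi),(w,\eta)\big)=\eta(v)-\xi(w)+\pi(\xi,\eta),\qquad d\bt(v,\xi)=v+\pi^{\sharp}\xi.\]
View $P$ as an isotropic submanifold of $\Sigma$. Then $TP^{\Omega}=T_PM\oplus TP^{\circ}$, and $\pi^\sharp$ vanishes on $TP^\circ$. This has three consequences.
\begin{itemize}
\item[(L1)] $d\bs=d\bt$ on $TP^{\Omega}$.
\item[(L2)] $\ker d\bs\cap TP^{\Omega}=0\oplus TP^{\circ}$ maps isomorphically onto a Lagrangian subbundle $V$ of the symplectic vector bundle $TP^{\Omega}/TP$.
\item[(L3)] A Lagrangian subspace $\Lambda\supset T_xP$ is complementary to $\ker d\bs$ if and only if $\Lambda/T_xP$ is complementary to $V_x$.
\end{itemize}

Let $\cB$ be the sheaf of germs of sections $b$ of $\bs$ such that $b^*\Omega=0$ and $b(x)=1_x$ for $x\in P$. By (L1), the map $\partial b:=\bt\circ b$ is tangent to the identity along $P$. So $b$ is a Lagrangian bisection and $\partial b\in\Aut$. The left translation $L_b(g)=b(\bt(g))g$ is a germ of a symplectomorphism which preserves $\bs$ and fixes the points of $P$. The product $bb':=L_b\circ b'$ makes $\cB$ a sheaf of groups, and $\partial$ a homomorphism. Equivalences act on bisections through their lifts to $\Sigma$. The lift of $\partial b$ is conjugation by $b$, so
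\begin{equation}\label{E:cross}
\partial(a(b))=a\,\partial(b)\,a^{-1},\qquad (\partial b)(b')=bb'b^{-1}.
\end{equation}

For $f_t\in I^2$, the flow of $X_{f_t\circ\bt}$ is $L_{b_t}$ for a path $b_t$ in $\cB$, and $\partial b_t$ is the flow of $X_{f_t}$. We say that $f_t$ \textbf{generates} $b_t$. If $f'_t$ generates $b'_t$, then
\begin{equation}\label{E:prod}
f_t+f'_t\circ(\partial b_t)^{-1}\quad\text{generates}\quad b_tb'_t.
\end{equation}
For $c\in\cC$, let $e^c$ be the endpoint of the path generated by $c$.

\begin{lemma}\label{L:ext}
Every germ in $\cB$ is the endpoint of a path generated by some $f_t\in I^2$. The maps $c\mapsto e^c$ and $\partial$ form a central extension
\[0\to\cC\to\cB\to\Inn\to1.\]
\end{lemma}
\begin{proof}
Let $b\in\cB_x$. Identify $\Sigma$ symplectically with $T^*M$ near $1_x$, so that the units form the zero section and the tangent space of the cotangent fiber at $1_x$ contains $0\oplus T_xP^{\circ}$. This tangent space and $\ker d\bs$ have the same intersection with $T_xP^{\Omega}$. Hence a Lagrangian submanifold containing $P$ is transverse to one of them at $1_x$ if and only if it is transverse to the other. So the image of $b$ is the graph of $df$, with $f\in I^2$, and the graphs of $t\,df$ give a path $b_t$ in $\cB_x$ from $1$ to $b$. The generator of $L_{b_t}$ is symplectic and right invariant, so it corresponds to a closed one-form on $M$. This form vanishes at the points of $P$, so it is $df_t$ with $f_t\in I^2$. This proves the first claim, and shows that $\partial\cB=\Inn$.

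If $\pi^{\sharp}_x\xi=0$, then the curve $\exp(x,t\xi)$ stays in $\bt^{-1}(x)$. Hence $e^c(x)=\exp(x,d_xc)$, and $c\mapsto e^c$ is injective. It is a homomorphism into $\ker\partial$ by \eqref{E:prod}.

Conversely, let $b(x)=\exp(x,\alpha_x)$ satisfy $\partial b=\id$. For $x$ close to $P$, the vector field $X_\xi$ with $\xi=\alpha_x$ has Lipschitz constant $\ell<1$, and its orbit through $x$ closes up at time one. The velocity of this orbit has mean zero, so its maximal norm $v$ satisfies $v\leq \ell v$. Thus $\pi^{\sharp}\alpha=0$. The sections $b_t(x)=\exp(x,t\alpha_x)$ then satisfy $\bt\circ b_t=\id$ and $i_{\dot b_t}\Omega=-\bt^*\alpha$, so that $\frac{d}{dt}b_t^*\Omega=-d\alpha$. Since $b_0$ and $b_1$ are Lagrangian, $\alpha$ is closed. So $\alpha=dc$ with $c\in\cC$, and $b=e^c$. The kernel of $\partial$ is central by \eqref{E:cross}.
\end{proof}

\begin{proposition}\label{P:van}
For every open set $W\subset P$, the set $H^1(W;\cB)$ has one element.
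\end{proposition}
\begin{proof}
Let $b_{ij}$ be a cocycle on a cover $\{W_i\}$ of $W$. Glue the germs of $\Sigma$ along the $W_i$ by the maps $L_{b_{ij}}$. We obtain a symplectic manifold $(Q,\Omega)$, which contains $W$ as an isotropic submanifold, and a submersion $\bs:Q\to M$. Properties (L2) and (L3) hold in $Q$, because they are local. A germ of a Lagrangian section of $\bs$ through $W$ is the same as a family $b_i\in\cB(W_i)$ with $b_i=b_{ij}b_j$. So we need to find such a section.

A metric on $TW^{\Omega}/TW$ gives, by polar decomposition, a compatible complex structure $J$. Let $\Lambda\subset T_WQ$ be the preimage of $JV$. It is a Lagrangian subbundle which contains $TW$ and is complementary to $\ker d\bs$. Using a tubular neighborhood, choose a submanifold $L\supset W$ with $T_WL=\Lambda$, and a retraction $r$ of a neighborhood of $W$ onto $L$.

The closed form $\beta=\Omega_{|L}$ vanishes at the points of $W$. So it has a primitive which vanishes to second order along $W$. The forms $\Omega-t\,r^*\beta$ are symplectic near $W$, and Moser's method gives a germ $\psi$, tangent to the identity along $W$, with $\psi^*(\Omega-r^*\beta)=\Omega$. Since $L$ is Lagrangian for $\Omega-r^*\beta$, the submanifold $\psi^{-1}(L)$ is Lagrangian for $\Omega$. It contains $W$ and is tangent to $\Lambda$, so it is the image of the required section.
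\end{proof}

\section{The classification Theorem}

\subsection*{The period class}
Let $\pi'$ have trivial outer holonomy, and let $\tau$ be a global section of $\cT(\pi')$. Represent $\tau$ by local equivalences $\varphi_i$, and write
\[\varphi_i^{-1}\varphi_j=\partial b_{ij},\qquad b_{ij}b_{jk}=e^{c_{ijk}}b_{ik}.\]
The \textbf{period class} is
\[\per(\pi',\tau):=[c_{ijk}]\in H^2(P;\cC).\]
By \eqref{E:glue}, the pairs $(\pi',\tau)$ modulo equivalence form the set $H^1(P;\Inn)$. In these terms, $\per$ is the connecting map of the central extension in Lemma \ref{L:ext}.

The group $H^0(P;\Out)$ acts simply transitively on the sections of $\cT(\pi')$. Put $\kappa(\sigma):=\per(\pi,\sigma)$ for $\sigma\in H^0(P;\Out)$. Then
\begin{equation}\label{E:action}
\per(\pi',\tau\sigma)=\sigma^*\per(\pi',\tau)+\kappa(\sigma).
\end{equation}
Indeed, represent $\sigma$ by automorphisms $s_i$, with $s_i^{-1}s_j=\partial k_{ij}$. Then $\tau\sigma$ gives rise to the cochain $s_i^{-1}(b_{ij})k_{ij}$. By \eqref{E:cross} we have $k_{ij}\,s_j^{-1}(b_{jk})=s_i^{-1}(b_{jk})\,k_{ij}$, and \eqref{E:action} follows. The affine action in Theorem \ref{T:class} is $c\mapsto\sigma^*c+\kappa(\sigma)$.

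\subsection*{Proof of Theorem \ref{T:class}}
For (b), by \eqref{E:action}, it suffices to show that $\per:H^1(P;\Inn)\to H^2(P;\cC)$ is bijective.

Suppose that the cocycles $\partial b_{ij}$ and $\partial b'_{ij}$ have the same period class. After multiplying $b'$ by a cochain in $\cC$, they give the same cocycle $c_{ijk}$. Write $\partial b_{ij}=\varphi_i^{-1}\varphi_j$, for equivalences $\varphi_i$ from $\pi$ to some $\pi'$. Consider the bisections $d_{ij}:=\varphi_i(b'_{ij}b_{ij}^{-1})$ of $\pi'$. By \eqref{E:cross},
\[d_{ij}d_{jk}=\varphi_i\big(b'_{ij}b'_{jk}(b_{ij}b_{jk})^{-1}\big)=d_{ik}.\]
Proposition \ref{P:van}, applied to $\pi'$, gives $u_i\in\cB(W_i)$ with $d_{ij}=\varphi_i(u_i)\varphi_j(u_j)^{-1}$. By \eqref{E:cross} this says that $b'_{ij}=u_ib_{ij}u_j^{-1}$. So the two cocycles are cohomologous, and $\per$ is injective.

Let $c_{ijk}$ be a cocycle in $\cC$. The Rectification Lemma of the Appendix, applied to $a_{ij}=\id$ and $\mu_{ijk}=e^{-c_{ijk}}$, gives bisections with $b_{ij}b_{jk}=e^{c_{ijk}}b_{ik}$. So $\per$ is surjective.

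For (a), lift a cocycle representing $\rho$ to sections $a_{ij}$ of $\Aut$, and choose bisections $\mu_{ijk}$ with $a_{ij}a_{jk}=\partial(\mu_{ijk})a_{ik}$. Computing $a_{ij}a_{jk}a_{kl}$ in two ways, we find sections $\zeta_{ijkl}$ of $\cC$ with
\[a_{ij}(\mu_{jkl})\,\mu_{ijl}=e^{\zeta_{ijkl}}\mu_{ijk}\,\mu_{ikl}.\]
This is the usual Eilenberg--MacLane obstruction, a three-cocycle with values in $\cC^{\rho}$. Multiplying $\mu$ by a cochain in $\cC$ changes $\zeta$ by its coboundary. Other lifts $a_{ij}$ are obtained by the modifications \eqref{E:mod} of the Appendix, which do not change $\zeta$. So $\mathrm{ob}(\rho):=[\zeta]$ is well defined.

If $\rho$ is an outer holonomy, we can take $\mu=1$, and so $\mathrm{ob}(\rho)=0$. Conversely, if $\mathrm{ob}(\rho)=0$, we can arrange that $\zeta=0$. The Rectification Lemma then turns $a_{ij}$ into a cocycle in $\Aut$ with the same image in $\Out$. \qed

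\subsection*{Symplectic leaves}
Let $P=S$ be a leaf. By the splitting theorem \cite{We}, near $x$ we have $M=U\times N$ and $\pi=\pi_U+\pi_N$. Here $U\subset S$ is open, with Darboux coordinates $u$, and $N=\{u=0\}$.

\begin{lemma}\label{L:split}
If $\pi'$ has the same first jet as $\pi$ along $S$, then near $x$ it is equivalent to $\pi_U+\pi'_N$.
\end{lemma}
\begin{proof}
We follow the proof of the splitting theorem, keeping track of first jets. Let $(q,p)$ be the first pair of Darboux coordinates. Define $p'$ by $\{q,p'\}'=1$ and $p'=0$ on $\{p=0\}$. Then $\{q,p'-p\}'\in I^2$, and the $\pi'$-flow of $q$ preserves $I^2$, so $p'-p\in I^2$. Replace each remaining coordinate by the function which agrees with it on $\{q=p=0\}$ and is invariant under the commuting $\pi'$-flows of $q$ and $p'$. For the same reason, it changes by an element of $I^2$.

This change of coordinates is tangent to the identity along $S$, fixes $N$ pointwise, and splits off the factor $\partial_q\wedge\partial_{p'}$ from $\pi'$. We conclude by induction.
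\end{proof}

\begin{lemma}\label{L:product}
Let $y\in U$. Every germ at $y$ of an equivalence $\varphi$ from $\pi$ to $\pi_U+\pi'_N$ has the form $(\id\times a)\circ\partial b$, where $b\in\cB_y$ and $a$ is an equivalence from $\pi_N$ to $\pi_N'$. An automorphism $\id\times a$ of $\pi$ is inner at $y$ if and only if $a$ is inner.
\end{lemma}
\begin{proof}
The functions $\bar u=u\circ\varphi$ have the same constant brackets as $u$, and $\bar u\equiv u$ modulo $I^2$. So the functions $H_i=u_i\circ\bt-\bar u_i\circ\bs$ on $\Sigma$ commute, and they vanish on $U$. Along $U$, the differential $dH_i$ annihilates the Lagrangian $TM$. Hence $X_{H_i}$ is tangent to $M$ there, and applying $d\bt$ shows that it equals $X_{u_i}$. Thus $C=\{H=0\}$ is a coisotropic submanifold, $U$ is a leaf of its characteristic foliation, and $T_yM\subset T_yC$.

In the local symplectic reduction of $C$, choose a germ of a Lagrangian submanifold tangent to the image of $T_yM$. Its preimage is Lagrangian, contains $U$ near $y$, and is tangent to $M$ at $y$. So it is the image of some $b\in\cB_y$, and $u\circ\partial b=\bar u$. The Poisson map $\varphi\circ(\partial b)^{-1}$ preserves the functions $u_i$, hence also the vector fields $\partial_{u_i}$. So it has the form $\id\times a$.

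The groupoid $\Sigma$ is the product of the pair groupoid of $U$ and the groupoid $\Sigma_N$ of $N$. If $\partial b=\id\times a$, then the first component of $b$ takes values in the units. So the second component, restricted to $\{y\}\times N$, is a Lagrangian bisection of $\Sigma_N$ inducing $a$, and $a$ is inner. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:leaf}]
The Casimirs of $U\times N$ are those of $N$. By Lemma \ref{L:product}, the map $a\mapsto\id\times a$ induces an isomorphism $\Out(N)\to\Out_y$ for every $y\in U$. This proves (b).

By the two lemmas, $\pi$ and $\pi'$ are equivalent near $x$ if and only if $\pi_N$ and $\pi'_N$ are equivalent. Let $\varphi$ be an equivalence near $x$, and let $\chi_t$, $\chi'_t$ be the Hamiltonian flows of one function for $\pi$ and $\pi'$. Their generators agree modulo $I^2\X$, so the flows have the same first jet along $S$. Hence $\chi'_t\varphi\chi_t^{-1}$ is an equivalence near $\chi_t(x)$. Every point of $S$ is reached in finitely many such steps, which proves (a).
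\end{proof}

\section{From formal to analytic equivalence}

From now on all Poisson structures are analytic.

\subsection*{The reductive local model}
Let $\g=\fs\oplus\fz$, with $\fs$ semisimple and $\fz$ the center. On $U\times\g^*$ we use coordinates $(u,\xi,z)$ centered at $x$, where $\xi$ and $z=(z_1,\ldots,z_d)$ are bases of $\fs$ and $\fz$. Let $p$ be a system of basic invariant polynomials on $\fs^*$. The Casimir germs at $x$ form the ring $\R\{p,z\}$ of convergent power series \cite{Lu}, and the formal Casimirs form its completion $\R[[p,z]]$.

For a $d$-tuple $h$ of Casimirs which agrees with $z$ to first order along $U$, the map
\[\Phi_h(u,\xi,z):=(u,\xi,h)\]
is a Poisson automorphism. We will also use the rescalings $m_t(u,\xi,z)=(tu,t^2\xi,t^2z)$, which multiply $\pi$ by constants. If $\varphi$ is tangent to the identity along $U$, then $m_t^{-1}\varphi m_t$ extends to an analytic path from $\id$ to $\varphi$.

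\begin{lemma}\label{L:red}
Let $\g=\g'\oplus\g''$ be a sum of ideals, and let $P=U\times\g'^*$.
\begin{itemize}
\item[(a)] A germ at $x$ of a Poisson vector field $Y$ with $Y(z)=0$ is Hamiltonian: $Y=X_f$. If $Y\in I^2\X$, we can take $f\in I^2$. This also holds with a time parameter.
\item[(b)] A germ $a\in\Aut_x$ is inner if and only if $z\circ a=z$, and then it fixes all Casimirs.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Since $Y$ preserves the constant brackets of the $u_i$, the Poincar\'e lemma in the variables $u$ gives $f_1$ with $Y(u)=X_{f_1}(u)$. The field $Y'=Y-X_{f_1}$ annihilates $u$ and $z$, and so its coefficients do not depend on $u$. The map $\xi\mapsto Y'(\xi)$ is a one-cocycle of $\fs$. Whitehead's lemma, applied in each degree, gives $f_2$ with $Y'=X_{f_2}$. Whitehead's homotopy operators are uniformly bounded on the unitary representations of the compact real form (\cite{Co84}, \cite[\S3]{Zu}). So $f_2$ converges, and depends analytically on parameters. Both steps preserve $I^2$.

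(b) Inner automorphisms fix all Casimirs. If $z\circ a=z$, then the generator of the path $m_t^{-1}am_t$ is a Poisson vector field in $I^2\X$ which annihilates $z$, and (a) applies.
\end{proof}

\subsection*{Taylor expansions}
Let $S$ be a leaf. A hat will denote formal power series along $S$ with smooth coefficients. We have $\{\hat I^k,\hat I^l\}\subset\hat I^{k+l-1}$, and for $f\in\hat I^2$ the derivation $X_{f\circ\bt}$ raises the order of vanishing along $\bt^{-1}(S)$. So the formal flows $\exp X_{f\circ\bt}$ are defined, and by the Campbell--Hausdorff formula they form a sheaf of groups $\hat\cB$. Each of them determines its $f$. The homomorphism $\exp X_{f\circ\bt}\mapsto\exp X_f$ makes $\hat\cB$ a central extension of the formal inner automorphisms by the sheaf $\hat\cC$ of formal Casimirs in $\hat I^2$.

By the Magnus expansion, the formal flow of a time-dependent Hamiltonian in $\hat I^2$ lies in $\hat\cB$, and \eqref{E:prod} holds formally. By Lemma \ref{L:ext}, the Taylor expansion of $L_b$ along $\bt^{-1}(S)$ defines a morphism of central extensions $\cB\to\hat\cB$. Therefore period classes are defined formally, and they commute with Taylor expansion. For $P=U$, Lemma \ref{L:red} holds formally too: in (b), apply (a) to $\log a$.

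\subsection*{The period equation}
Let $S$ be as in Theorem \ref{T:conv}, and let $F$ be its Casimir holonomy group. The covering $\wS\to S$ extends to a tubular neighborhood, and every Casimir germ extends along $\wS$. Since $F$ is finite, pullback gives an inclusion
\begin{equation}\label{E:transfer}
H^2(S;\cC)\subset H^2(\wS;\cC)=\mathrm{Hom}\big(H_2(\wS;\mathbb{Z}),\cC_x\big).
\end{equation}

The quotient by $\cC_x$ of the space of Casimirs vanishing at $x$ is $\fz$. Choose an $F$-invariant complement of $\cC_x$ in this space. After a change of coordinates $\Phi_h$, we may assume that $z$ is a basis of it. In the same way, $\wS$ is covered by charts $U_i\times\g^*$ whose central coordinates are the global functions $z$. We write $\Phi_{h,i}$ for the map $\Phi_h$ in the $i$-th chart. A $d$-tuple of functions along $\wS$ is \textbf{equivariant} if $F$ transforms it by the same matrices as $z$.

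\begin{lemma}\label{L:tuples}
The map $\sigma\mapsto z\circ\sigma$ identifies $H^0(S;\Out)$ with the set of equivariant tuples of Casimirs $h\equiv z$ modulo $I^2$. If $\pi'$ is locally equivalent to $\pi$, and its Casimir germs extend along $\wS$, then its outer holonomy is trivial.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{L:red}(b), since $z\circ\Phi_{h,i}=h$. For the same reason, $\varphi\mapsto z\circ\varphi^{-1}$ identifies the germs in $\cT(\pi')$ with the tuples $z'$ of Casimir germs of $\pi'$ such that $z'\equiv z$ modulo $I^2$. Extend one such tuple along $\wS$. The congruence persists by analytic continuation. Averaging over $F$ makes the tuple equivariant, and then it defines a section of $\cT(\pi')$ over $S$.
\end{proof}

Let $\sigma_h$ be the section corresponding to $h$. We show that $\kappa(\sigma_h)$ depends on $h$ by substitution in a convergent power series, with no derivatives of $h$.

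Let $V_{a,i}$ be the Poisson vector field $\partial/\partial z_a$ of the $i$-th chart. By Lemma \ref{L:red}(a), there are functions $g_{a,ij}$ with $V_{a,j}-V_{a,i}=X_{g_{a,ij}}$. Then
\[\theta_{a,ijk}:=g_{a,ij}+g_{a,jk}-g_{a,ik}\]
is a cocycle of Casimirs on $\wS$. Let $\theta_a^{\gamma}\in\R\{p,z\}$ be its value on $\gamma\in H_2(\wS;\mathbb{Z})$.

\begin{lemma}\label{L:period}
For every $\gamma\in H_2(\wS;\mathbb{Z})$,
\begin{equation}\label{E:period}
\langle\kappa(\sigma_h),\gamma\rangle=K^{\gamma}(p,z,h):=\sum_{a=1}^d(h_a-z_a)\int_0^1\theta_a^{\gamma}\big(p,z+t(h-z)\big)\,dt.
\end{equation}
The same formula holds when $h$ is formal.
\end{lemma}
\begin{proof}
Put $s_i^t:=\Phi_{z+t(h-z),i}$. On overlaps these maps differ by inner automorphisms, so they act in the same way on Casimirs, namely by $(p,z)\mapsto(p,z+t(h-z))$. The generator of $s_i^t$ is $\sum_a k^t_aV_{a,i}$, where the tuple $k^t=(h-z)\circ(s_i^t)^{-1}$ has entries in $\cC$ and does not depend on $i$. Let $f^t_{ij}=\sum_a k_a^tg_{a,ij}\in I^2$. Then $(s_i^t)^{-1}s_j^t$ is the Hamiltonian flow of $f_{ij}^t\circ s_i^t$.

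Let $b_{ij}^t$ be the path generated by this function. By \eqref{E:prod}, the path $b^t_{ij}b^t_{jk}$ is generated by
\[(f^t_{ij}+f^t_{jk})\circ s_i^t=f^t_{ik}\circ s_i^t+c^t_{ijk},\qquad c^t_{ijk}:=\sum_a(h_a-z_a)\,(\theta_{a,ijk}\circ s_i^t).\]
Since $c^t_{ijk}$ is a Casimir, $b^1_{ij}b^1_{jk}=e^{c_{ijk}}b^1_{ik}$ with $c_{ijk}=\int_0^1c^t_{ijk}\,dt$. Evaluating on $\gamma$ gives \eqref{E:period}. For formal $h$, the same computation takes place in $\hat\cB$.
\end{proof}

\subsection*{Proof of Theorem \ref{T:conv}}
We use the equivariant form, due to Bierstone and Milman \cite{BM}, of Artin's approximation theorem \cite{Ar}.

\medskip
\noindent\emph{Let a finite group act linearly on $\R^r$ and $\R^d$, and let $E(w,h)=0$ be a finite system of convergent equations at $0\in\R^r\times\R^d$. If $\hat h(w)$ is an equivariant formal solution with $\hat h(0)=0$, then there are equivariant convergent solutions which agree with $\hat h$ to any prescribed order.}
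\medskip

Let $\hat\psi$ be the Taylor expansion of a formal equivalence from $\pi$ to $\pi'$.

\emph{Step 1: $\pi'$ is locally equivalent to $\pi$.} By the analytic Levi decomposition \cite[Theorem 1.1]{Zu}, an analytic change of coordinates tangent to the identity brings $\pi'_N$ to the form
\[\pi_{\fs}+\sum_{a<b}f_{ab}\,\partial_{z_a}\wedge\partial_{z_b},\]
where $\pi_\fs$ is the linear structure on $\fs^*$. Let $2k$ be the maximal rank of $\pi$ near $x$. Then $\wedge^{k+1}\pi=0$. So $\wedge^{k+1}\pi'$ has zero Taylor series, and it vanishes near $x$. This forces $f_{ab}=0$ on the dense set where $\pi_\fs$ has maximal rank. Thus $\pi'_N$ is equivalent to $\pi_N$, and Theorem \ref{T:leaf} applies.

\emph{Step 2: the outer holonomy is trivial.} Taylor expansion and $\hat\psi$ embed the local system of Casimirs of $\pi'$ into that of formal Casimirs of $\pi$. The latter is constant on $\wS$. By Lemma \ref{L:tuples}, $\cT(\pi')$ has a section $\tau$. Let $c=\per(\pi',\tau)$.

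\emph{Step 3: $c$ lies in the orbit of $0$.} Represent $\tau$ by equivalences $\varphi_i$, and put $\hat s_i=\hat\psi^{-1}\varphi_i$. These are formal automorphisms of $\pi$, and $\hat s_i^{-1}\hat s_j=\varphi_i^{-1}\varphi_j$ is inner. So $\hat h=z\circ\hat s_i$ is an equivariant tuple of formal Casimirs, independent of $i$, and the Taylor expansion of $c$ is $\kappa(\sigma_{\hat h})$. By Lemma \ref{L:period}, $\hat h$ solves the system
\begin{equation}\label{E:system}
K^{\gamma}(p,z,h)=\langle c,\gamma\rangle(p,z),\qquad\gamma\in H_2(\wS;\mathbb{Z}).
\end{equation}
These equations belong to the Noetherian ring $\R\{p,z,h\}$, so finitely many of them imply the others. The finite group $F$ acts on $\R\{p,z\}$ by automorphisms, hence linearly in suitable analytic coordinates $w$. The approximation theorem gives an equivariant convergent solution $h$ which agrees with $\hat h$ to first order in $w$. In particular $h\equiv z$ modulo $I^2$.

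By \eqref{E:transfer} and Lemma \ref{L:period}, $c=\kappa(\sigma_h)$. By Theorem \ref{T:class}(b), $\pi'$ is analytically equivalent to $\pi$. \qed

\begin{example}\label{Ex}
By Cremer's theorem (see \cite[\S11]{Mi}), there is a number $\lambda$ of modulus one, not a root of unity, such that $f(w)=\lambda w+w^2$ is not holomorphically linearizable at $0\in\mathbb{C}$. Suspend the pair $(f,\id)$ over the torus $S=\mathbb{T}^2$, and pull back an area form of $S$ to the leaves. This gives an analytic Poisson structure with zero transverse structure.

Since $f$ is formally linearizable, this structure is formally equivalent along $S$ to the one obtained from the rotation $w\mapsto\lambda w$. An equivalence would conjugate $f$ to the rotation. The fixed point of $f$ would then be stable, hence holomorphically linearizable. So Theorem \ref{T:conv} fails for infinite Casimir holonomy.
\end{example}

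\section{Proofs of the applications}

\subsection*{Normal forms around leaves}

\begin{proof}[Proof of Corollary \ref{C:nf}]
The structure $\pi^1_S$ couples the linear Poisson structures on the fibers of the normal bundle by a linear connection, whose parallel transport preserves these structures and whose horizontal spaces are tangent to the leaves \cite{Vo01}. So its transverse structure is linear, and its Casimir holonomy is induced by automorphisms of $\g=\fs\oplus\fz$. The inner automorphisms of $\fs$ fix the Casimirs and have finite index in the automorphism group of $\fs$. Under the hypothesis of (a), the Casimir holonomy group is therefore finite, and Theorem \ref{T:conv} applies to $\pi^1_S$.

In (b), $\pi_1(S)$ is finite, and $\pi$ is formally linearizable by \cite[Corollary 1.6]{Ma12}. So (a) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:ss}]
By Conn's theorem \cite{Co84} and Theorem \ref{T:leaf}, all analytic structures with the given first jet are locally equivalent. By Lemma \ref{L:red}(b), $\Out$ is trivial. So Theorem \ref{T:class} gives $\cM(\pi)=H^2(S;\cC)$.

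Triviality of $\Out$ also identifies the local system of Casimirs of each of these structures with that of $\pi^1_S$, which has finite monodromy. So Theorem \ref{T:conv} applies to each of them.

Finally, $H^2(S;\cC)=\mathrm{Hom}_F(H_2(\wS;\R),\cC_x)$. The group $F$ acts faithfully on $\R\{p\}$, so each of its irreducible representations occurs in the maximal ideal $\cC_x$. Hence $H^2(S;\cC)=0$ if and only if $H_2(\wS;\R)=0$.
\end{proof}

\subsection*{Rigidity around Poisson submanifolds}
In this subsection $I$, $\cC$, $\Out$ and $\cT=\cT(\pi')$ refer to $P$. The corresponding sheaves for a leaf $S\subset P$ carry the subscript $S$.

\begin{proof}[Proof of Theorem \ref{T:sub}]
Each leaf $S\subset P$ is compact, with finite fundamental group and reductive isotropy. By Corollary \ref{C:nf}(a), $\pi$ is analytically linearizable around $S$. The structure group of $Q_S$ is compact, so $S$ has a basis of neighborhoods which are unions of compact leaves. By Theorem \ref{T:conv}, $\pi$ and $\pi'$ are analytically equivalent along $S$.

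\emph{Step 1: $\pi'$ is locally equivalent to $\pi$ along $P$.} Take a chart $U\times\g^*$ for $\pi$ at $x\in S$. The conormal space of $P$ at $x$ is an ideal $\g''=\fs''\oplus\fz''$ of $\g$; let $\g'$ be a complementary ideal. Any Poisson submanifold through $x$ with this conormal space is invariant under Hamiltonian flows. So it is the product of $U$ with the graph of an $\fs$-equivariant map $\g'^*\to\g''^*$ vanishing to second order. Such a map takes values in $\fz''^*$, and its components are Casimirs. Hence some $\Phi_h$ maps the submanifold onto $U\times\g'^*$.

Let $\varphi$ be an equivalence along $S$ from $\pi$ to $\pi'$. Applying the preceding remark to $P$ and to $\varphi^{-1}(P)$, we may assume near $x$ that $P=U\times\g'^*$ and $\varphi(P)=P$. Since $\pi'\equiv\pi$ modulo $I^2$, the maps $m_t^{-1}\varphi m_t$ induce automorphisms of the Poisson algebra $\cO_x/I^2$. Their generator $Y_t$ induces a derivation of it.

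Identify $\cO_x/I^2$ with the functions which are affine in $\g''^*$, a subspace preserved by $\fs$ and by the $\partial_{u_i}$. The central elements $Y_t(z_a)$ are then represented by Casimirs $k^t_a$. The proof of Lemma \ref{L:red}(a), read modulo $I^2$, gives functions $f_t$ with
\[Y_t\equiv X_{f_t}+\sum_a k_a^t\,\partial_{z_a}\pmod{I^2\X}.\]
The flow $\chi_t$ of the right hand side preserves $\pi$, and $\chi_1$ has the same first jet as $\varphi$ along $P$. So $\varphi\chi_1^{-1}$ is an equivalence along $P$ near $x$.

\emph{Step 2: for every leaf $S\subset P$, the vectors $(\theta_a^{\gamma}(0))_a$ span $\R^d$.} Let $\lambda\in\R^d$ be orthogonal to them. Put $V_i=\sum\lambda_aV_{a,i}$ and $g_{ij}=\sum\lambda_ag_{a,ij}$. On $\wS$, the coboundary of $g_{ij}$ is a constant cocycle with trivial class. After subtracting constants, we can therefore write $g_{ij}=g_j-g_i$ on $\wS$, with smooth functions $g_i$.

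The Poisson vector fields $V_i-X_{g_i}$ then agree along $\wS$. They define a one-cocycle of the algebroid $A_{\wS}$, whose value on $dz_a$ is $\lambda_a$. This algebroid is the Atiyah algebroid of $Q_S\to\wS$. The structure group is compact, so $H^1(A_{\wS})$ injects into $H^1(Q_S;\R)=0$. Hence the cocycle is exact. It then vanishes on the isotropy, and $\lambda=0$.

Choose $d$ cycles $\gamma$ for which these vectors form a basis. By \eqref{E:period}, the corresponding $d$ equations in \eqref{E:system} express $h-z$ as a matrix of Casimirs applied to the periods $\langle c,\gamma\rangle$. We conclude:
\begin{equation}\label{E:ideal}
\text{the entries of $h-z$ lie in the ideal generated by the periods of }\kappa(\sigma_h).
\end{equation}

\emph{Step 3: $\cT$ has a section whose period class vanishes on every leaf.} Fix a leaf $S\subset P$. By Lemma \ref{L:red}(b), $\Out_{|S}$ is the subsheaf of $\Out_S$ given by the tuples $h\equiv z$ modulo $I^2$. The proof of Lemma \ref{L:tuples}, with $I$ the ideal of $P$, gives a section $\tau$ of $\cT_{|S}$. Its period class $c$ lies in $H^2(S;\cC)$, which injects into $H^2(S;\cC_S)$ as in \eqref{E:transfer}.

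The two structures are equivalent along $S$, so $c=\kappa(\sigma_h)$ for a section $\sigma_h$ of $\Out_S$. By \eqref{E:ideal}, $\sigma_h$ is a section of $\Out_{|S}$. By \eqref{E:action}, the section $\tau_S:=\tau\sigma_h^{-1}$ has period class zero. It is the only such section of $\cT_{|S}$, again by \eqref{E:action} and \eqref{E:ideal}.

The section $\tau_S$ extends to a saturated neighborhood of $S$ in $P$ on which its period class vanishes. By uniqueness, the extension restricts to $\tau_{S'}$ on each nearby leaf $S'$. So the $\tau_S$ form a global section of $\cT$. Let $c\in H^2(P;\cC)$ be its period class.

\emph{Step 4: $c=0$.} Let $q:P\to B$ be the projection to the leaf space. The stalks of $R^iq_*\cC$ are the groups $H^i(S;\cC)$. These vanish for $i=1$, because $\cC_{|S}$ is a local system of vector spaces and $\pi_1(S)$ is finite. By the Leray spectral sequence, $c$ comes from $H^2(B;q_*\cC)$.

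By Cartan's Theorem B \cite{Ca,Gr}, the coherent sheaf $I^2$ has no higher cohomology on $P$ or on any leaf. So $H^2(B;q_*I^2)=H^2(P;I^2)=0$. It remains to show that $q_*\cC$ is a direct summand of $q_*I^2$.

For a function $f$ defined near $S$, let $\mathrm{Av}(f)$ be the function whose value on each nearby leaf is the mean of $f$ for the Liouville measure. We compute it in the linear model over $\wS$, where $\dim S=2n$. Let $\mathrm{Av}_0$ be the operator which averages over the compact adjoint group in each fiber, identifies the invariant functions on different fibers by parallel transport, and integrates over $\wS$ against $\omega_S^n$. The Liouville measure of a leaf is, up to a constant, the product of that of the coadjoint orbits with the top power $J\omega_S^n$ of the coupling form. Here $J$ is analytic and equals $1$ on $\wS$. Hence
\[\mathrm{Av}(f)=\mathrm{Av}_0(Jf)/\mathrm{Av}_0(J)\]
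is an analytic Casimir. Since $P$ is a union of leaves, $\mathrm{Av}_0$ preserves $I^2$. So $\mathrm{Av}$ is a projection of $q_*I^2$ onto $q_*\cC$. Thus $c=0$, and Theorem \ref{T:class}(b) concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:rigid}]
By \cite[Corollary 1.5]{Ma12}, both structures are formally equivalent, along each leaf $S\subset P$, to their common first order approximation $\pi^1_S$. So Theorem \ref{T:sub} applies. For the unit sphere in $\g^*$, every $Q_S$ is the compact simply connected group $G$ integrating $\g$, and $H^2(G;\R)=0$.
\end{proof}

\section*{Appendix: Rectification of gluing data}

We prove here the existence statement used in Theorem \ref{T:class}. Its only geometric inputs are \eqref{E:glue} and Proposition \ref{P:van}. It matters that the latter holds over every open set.

A \textbf{gluing datum} on an open cover $\{W_i\}$ of $P$ consists of germs $\pi_i$ along $W_i$ of Poisson structures tangent to $P$, equivalences $a_{ij}$ from $\pi_j$ to $\pi_i$ over $W_{ij}$, and sections $\mu_{ijk}$ over $W_{ijk}$ of the sheaf $\cB$ of $\pi_i$, such that
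\begin{equation}\label{E:datum}
a_{ij}a_{jk}=\partial(\mu_{ijk})\,a_{ik},\qquad \mu_{ijk}\,\mu_{ikl}=a_{ij}(\mu_{jkl})\,\mu_{ijl}.
\end{equation}
Its \textbf{modification} by bisections $b_{ij}$ of $\pi_i$ over $W_{ij}$ is
\begin{equation}\label{E:mod}
a'_{ij}=\partial(b_{ij})\,a_{ij},\qquad\mu'_{ijk}=b_{ij}\,a_{ij}(b_{jk})\,\mu_{ijk}\,b_{ik}^{-1}.
\end{equation}
By \eqref{E:cross}, a modification preserves the first identity in \eqref{E:datum}. It multiplies both sides of the second by $b_{ij}\,a_{ij}(b_{jk})\,a_{ij}a_{jk}(b_{kl})$ on the left and by $b_{il}^{-1}$ on the right. So the result is again a gluing datum. A composition of modifications is a modification.

\begin{rectification}
After refining the cover, every gluing datum has a modification with $\mu'=1$. In particular, $a'_{ij}$ is then a cocycle.
\end{rectification}
\begin{proof}
Every open cover of a manifold is refined by a cover made of finitely many families, each consisting of pairwise disjoint open sets. Replacing each family by its union, we may assume that the cover is finite, say $W_0,\ldots,W_n$. It suffices to consider increasing indices. We argue by induction on $n$, the case $n\leq1$ being trivial.

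By \eqref{E:glue}, we can transport the datum so that $a_{01}=\id$ and $\pi_0$, $\pi_1$ are restrictions of one germ along $W=W_0\cup W_1$. For $k\geq2$, the bisection $\mu_{01k}$ is a one-cocycle for the cover $\{W_{0k},W_{1k}\}$ of $W\cap W_k$, with values in the sheaf $\cB$ of that germ. By Proposition \ref{P:van},
\[\mu_{01k}=b_{1k}^{-1}b_{0k}\]
for some bisections $b_{0k}$ over $W_{0k}$ and $b_{1k}$ over $W_{1k}$.

Modify the datum by these bisections, taking all other $b_{ij}$ equal to $1$. Then $\mu_{01k}=1$ for all $k$. Now \eqref{E:datum} gives $a_{0k}=a_{1k}$ on $W_{01k}$ and $\mu_{0kl}=\mu_{1kl}$ on $W_{01kl}$. So the datum comes from a datum on the cover $W,W_2,\ldots,W_n$. By induction, the latter has a modification with $\mu'=1$, and this restricts to the required one.
\end{proof}

\end{document}
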